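# Minimax super-resolution of complex sources in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donoho showed in 1992 that complex point sources of Rayleigh index r can be super-resolved by exhaustive search, with noise amplification between SRF^{2r−1} and SRF^{2r+1}, where SRF is the super-resolution factor. Morgenshtern and Candès obtained SRF^{2r} by linear programming for positive sources. They asked whether any feasible algorithm is stable for complex sources when r > 1. We give a convex program of polynomial size with noise amplification at most (C·SRF)^{2r−1}. This is the minimax rate, and C is independent of r and of the number of sources. The result holds in every dimension and at every noise level. It needs no grid, no minimum separation and no assumption on the amplitudes. In dimension one it holds at every density below the critical one.

## 1. Introduction

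### 1.1 The problem

Let $\mathbb T^D=(\mathbb R/\mathbb Z)^D$, with periodic sup-distance $|t-s|$. Put $e_k(t)=e^{2\pi i k\cdot t}$ and $\mathcal T_n=\operatorname{span}\{e_k:|k|_\infty\le n\}$. For a measure $\lambda$, write $\lambda(g)=\int g\,d\lambda$. We identify a function with the measure having that density. A set is *$\Delta$-separated* if its distinct points are at distance at least $\Delta$.

Fix $\kappa>0$, an integer $r\ge1$, and an integer cutoff frequency $m\ge\kappa r$.

**Definition.** The *Rayleigh class* $\mathcal R(r)$ consists of the measures $\mu=\sum_{s\in S}a_s\delta_s$, with $a_s\in\mathbb C$, for which $S$ is a union of $r$ sets that are each $(\kappa r/m)$-separated.

On a grid this contains the class $\mathcal R_D(2\kappa r,r)$ of Morgenshtern and Candès [2], with $f_c=m$. Up to $r$ atoms may be arbitrarily close together. For fixed $r$, the number of atoms may be proportional to the number of measurements.

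For $1\le p\le\infty$, with conjugate exponent $p'$, we measure size at bandwidth $n$ by
$$\|\lambda\|_{n,p}=n^{-D/p'}\sup\{|\lambda(g)|:\ g\in\mathcal T_n,\ \|g\|_{p'}\le1\}.$$
By duality, the supremum is the infimum of the $L^p$ norms of functions whose Fourier coefficients agree with those of $\lambda$ up to frequency $n$. A unit atom has size comparable to 1. The quantity $\|\lambda\|_{n,1}$ is at most the total variation of $\lambda$, and
$$\|\lambda\|_{n,2}^2=n^{-D}\sum_{|k|_\infty\le n}|\hat\lambda(k)|^2 .$$

We observe a blurred, noisy image $y\in\mathcal T_m$ with
$$\|y-\mu\|_{m,p}\le\varepsilon,\qquad \varepsilon>0. \tag{1}$$
The task is to estimate $\mu$ at a bandwidth $M\ge m$. The super-resolution factor is $\Lambda=M/m$.

### 1.2 Previous results

*The Rayleigh class.* Donoho [1] treated complex measures on a lattice in $\mathbb R$, with $\kappa=2$ and $p=2$. He showed that the optimal noise amplification lies between multiples of $\Lambda^{2r-1}$ and $\Lambda^{2r+1}$. His upper bound uses exhaustive search. Candès and Fernandez-Granda [3] obtained $\Lambda^2$ by convex programming when $r=1$.

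For positive measures on a grid, Morgenshtern and Candès [2] obtained $C(r)\Lambda^{2r}$ with $p=1$, and a lower bound of order $\Lambda^{2r-1}$. They assume $\kappa=1.87$ for $D=1$ and $\kappa=2.38$ for $D=2$. See [4] for arbitrarily fine grids. Their paper ends by asking whether a computationally feasible stable algorithm exists for complex signals in $\mathcal R_1(4r,r)$ with $r>1$, or whether that problem is computationally hard.

*Information-theoretic bounds for smaller classes.* Demanet and Nguyen [5] proved that the exponent is $2r-1$ for signals with $r$ atoms in total, and asked for Donoho's gap to be closed. Clustered configurations are studied in [6, 7]. Batenkov, Goldman and Yomdin [8] found the minimax rates for the locations and amplitudes of a cluster in dimension one. Liu and Zhang [9] studied a single cluster in higher dimensions. Diab and Batenkov [10] recently obtained the exponent $2r-1$ in every dimension, for grid measures clustered around prescribed separated centres. They leave the off-grid case open.

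*Algorithms for complex clusters.* Prony's method and ESPRIT are analysed in [11, 12]. The strongest result I know is that of Huang and Liu [13]. In dimension one, for separated clumps of at most $r$ atoms with minimum separation $\tau$, ESPRIT locates the atoms at the optimal order in $m\tau$. It takes the number $k$ of atoms as input. The noise must be below a multiple of $k^{-1}(m\tau)^{2r-2}\min|a_s|$, and the error bound contains a factor of order $k^2$. Bounds of this kind are not uniform over $\mathcal R(r)$, where amplitudes can be arbitrarily small and $k$ grows with $m$.

### 1.3 New results

Unless stated otherwise, $\kappa>\sqrt D$. The letters $C,c$ denote positive constants that depend **only on $D$ and $\kappa$**.

**Theorem 1.** Let $M\ge m$ be an integer and $1\le p\le\infty$. From $y,m,M,p,\varepsilon$ alone, the convex program of Section 2 produces an estimate $\nu$ such that
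$$\|\nu-\mu\|_{M,p}\le (CM/m)^{2r-1}\,\varepsilon$$
for every $r\le m/\kappa$ and every $\mu\in\mathcal R(r)$ satisfying (1). For $p\in\{1,2,\infty\}$ it is a second-order cone program, and $\nu$ is computed in $\operatorname{poly}(M^D)$ arithmetic operations.

The program is not told $r$, and the bound on its running time does not depend on $r$.

**Corollary 2 (the question of Morgenshtern and Candès).** Suppose also that $\mu=\sum x_s\delta_s$ lies on the grid $N^{-1}\mathbb Z^D/\mathbb Z^D$, with $N\ge m$. The program with $M=N$ yields $\hat x$ with
$$\|\hat x-x\|_{\ell^p}\le(CN/m)^{2r-1}\varepsilon .$$

In the flat-spectrum model $\mathbf s=\mathbf Q\mathbf x+\mathbf z$ of [2], condition (1) holds with $p=1$ whenever $\|\mathbf z\|_1\le\varepsilon$, and $N/m\le3\,\mathrm{SRF}$. Their question is the case $D=1$, $\kappa=2$. Even for positive signals, Corollary 2 improves both their exponent and their density conditions.

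**Corollary 3 (Donoho's exponent).** Let $\kappa>1$ and $0<\Omega\theta\le\pi$. Let $\mu,\mu'$ be measures on $\theta\mathbb Z\subset\mathbb R$ with summable amplitudes $x,x'$. Suppose each has at most $r$ atoms in every half-open interval of length $2\pi\kappa r/\Omega$. Then, with $\hat\mu(\omega)=\int e^{-i\omega t}d\mu(t)$,
$$\|x-x'\|_{\ell^2}\le\Big(\frac C{\Omega\theta}\Big)^{2r-1}\Big(\frac1\Omega\int_{-\Omega}^{\Omega}|\hat\mu-\hat\mu'|^2\,d\omega\Big)^{1/2}.$$

Thus Donoho's lower exponent is the true one.

**Theorem 4 (locations and amplitudes).** Let $\mu\in\mathcal R(r)$ satisfy (1) with $p=\infty$. Suppose $S$ is $\tau$-separated, where $\tau\le1/m$. For a suitable $C$, put
$$\eta_*=\big(C/(m\tau)\big)^{2r-1}\varepsilon,$$
and suppose $\eta_*\le|a_s|\le a_{\max}$ for all $s\in S$. Given $y,m,\varepsilon,\tau,r,\kappa,a_{\max}$, one can compute the number of atoms, and estimates satisfying
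$$|\hat s-s|\le\tau\,\eta_*/|a_s|,\qquad|\hat a_s-a_s|\le\eta_*\qquad(s\in S).$$
For fixed $D$ and $\kappa$, this takes $\operatorname{poly}(1/\tau,\log(a_{\max}/\varepsilon))$ arithmetic operations.

These are the minimax orders found in [8] for a cluster in dimension one. Here they are attained off the grid in every dimension, with constants independent of the number of atoms and of the dynamic range. Up to a constant, $p=\infty$ is the weakest form of (1).

The following complements use classical examples (compare [1, 2]).

**Proposition 5.**

1. Let $M\ge\max(m,2r)$. Every estimator has worst-case error at least $c\,(M/(2\pi m))^{2r-1}\varepsilon$, even for positive measures with $r$ atoms on $M^{-1}\mathbb Z^D/\mathbb Z^D$. This holds both in $\|\cdot\|_{M,p}$ and in $\ell^p$.
2. Let $D=1$, $\kappa<1$ and $\kappa r/m\le1-\kappa$. Then two distinct positive measures in $\mathcal R(r)$ have identical noiseless data.

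### 1.4 The idea

Every high-frequency polynomial $u$ agrees on $S$ with a polynomial $Gu$ of degree at most $m/2$, where $G$ has norm about $\Lambda^{r-1}$. Hence $\mu(uq)=\mu(Gu\cdot q)$. This relation is bilinear in the unknowns $\mu$ and $G$. If $q$ also has degree at most $m/2$, we may replace $\mu$ on the right by the data $y$. The relation then becomes linear.

The $G$ found in this way need not interpolate on $S$. But if $q$ vanishes on $S$, then $y(Gu\cdot q)$ is pure noise *whatever $G$ is*. So the estimate nearly annihilates all multiples of such $q$. Writing a test function as a low-frequency part plus such multiples costs a further factor $\Lambda^r$.

Several ingredients have precedents. Linear prediction goes back to Prony. Juditsky and Nemirovski [14] select norm-constrained filters from the data by convex optimization. Splitting the band into two halves parallels error-correcting pairs [15]. Multiplying $r$ polynomials, one for each separated subset, is the idea of [2]. Lemma 6 uses Ingham's method in the form found in [16], and Lemma 7 divides along segments as in Kergin interpolation [17].

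## 2. The program

Put $h=\lfloor m/2\rfloor$ and $\delta=m^{D/p'}\varepsilon$. Let $X=(6M)^{-1}\mathbb Z^D/\mathbb Z^D$. Write $\langle f\rangle$ for the average of $f$ over $X$, and $\|f\|_{X,p}$ for the associated $L^p$ norm. On $\mathcal T_{6M-1}$ this average equals the integral.

A matrix $R\in\mathbb C^{X\times X}$ acts on a function through its samples on $X$. Its absolute row sums are denoted by $|R|(t)=\sum_{x\in X}|R(t,x)|$.

**Program.** Over $\nu\in\mathcal T_{2M+h}$ and $G,R\in\mathbb C^{X\times X}$, minimize
$$\beta=\max\big\{\,\big\||G|\big\|_{X,\infty},\ \delta^{-1}\big\||R|\big\|_{X,p}\,\big\}$$
subject to the following constraints.

- **(a)** $\nu(f)=y(f)$ for all $f\in\mathcal T_m$.
- **(b)** Every column of $G$ is the restriction to $X$ of an element of $\mathcal T_h$.
- **(c)** $\nu(uq)=\langle\, q\,(y\cdot Gu+Ru)\,\rangle$ for all $u\in\mathcal T_{2M}$ and $q\in\mathcal T_h$.

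Return $\nu$ from any feasible point whose value is at most twice the minimum.

By (b), we regard $Gu$ as an element of $\mathcal T_h$. It suffices to impose (a) and (c) on exponentials, so the constraints are $O(|X|^2)$ linear equations. They are always satisfied by $\nu=y$, $G=0$, $R=\operatorname{diag}(y)$.

**Complexity.** We count arithmetic operations, comparisons and square roots, with the roots of unity given. Let $p\in\{1,2,\infty\}$, so that the objective is representable by second-order cones.

Constraint (c) determines $\nu$ from $v=(G,R/\delta)$. We are therefore minimizing a norm of $v$ over an explicit affine subspace. This norm is within a factor $L=2|X|$ of the Euclidean norm.

Let $v_0$ be the feasible point of least Euclidean norm. The minimum is at least $\|v_0\|_2/L$, a minimizer lies within $L^2\|v_0\|_2$ of $v_0$, and the objective is $L$-Lipschitz. After $T$ steps from $v_0$, the projected subgradient method has error at most $L^3\|v_0\|_2/\sqrt T$. So $L^8$ steps give a factor-two approximation. This crude bound proves the complexity claim of Theorem 1.

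## 3. Interpolation and division

Fix $\kappa_0,\kappa_1$ with $\sqrt D<\kappa_0<\kappa_1<\kappa$. The *spectrum* of a trigonometric polynomial is its set of frequencies.

**Lemma 6.** For $0<\Delta\le1$ there is an integer $b$ with $1\le b\le\kappa_1/\Delta$ and the following property. For every $\Delta$-separated $Z\subset\mathbb T^D$ there are polynomials $L_s$, $s\in Z$, with spectrum in $\{0,\dots,b-1\}^D$, such that
$$L_s(s')=\mathbf 1_{s=s'}\quad(s'\in Z),\qquad|L_s(t)|\le C(1+|t-s|/\Delta)^{-D-2}.$$
In particular,
$$\sum_s|L_s(t)|\le C,\qquad\sum_s|L_s(t)|\,|t-s|\le C\Delta,\qquad\|L_s\|_1\le C\Delta^D. \tag{2}$$

*Proof.* The first Dirichlet eigenvalue of the unit cube is $D\pi^2$, which is less than $\kappa_0^2\pi^2$. So there is $H\in C_c^\infty((-\frac12,\frac12)^D)$ for which
$$w(\xi)=(\kappa_0^2/4-|\xi|_2^2)\,|\hat H(\xi)|^2$$
has integral 1. Here $\hat H(\xi)=\int H(x)e^{-2\pi i\xi\cdot x}dx$. The function $w$ is Schwartz. Its inverse transform $\check w$ vanishes outside $(-1,1)^D$, and $\check w(0)=1$.

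Put $\xi_0=(\frac{\kappa_0}{2\Delta}-1)(1,\dots,1)$ and $w_k=\Delta^Dw(\Delta(k-\xi_0))$. Poisson summation gives
$$\sum_{k\in\mathbb Z^D}w_ke_k(t)=\sum_{j\in\mathbb Z^D}e^{2\pi i\xi_0\cdot(t+j)}\,\check w\big((t+j)/\Delta\big).$$
This equals 1 at $t=0$ and vanishes when $|t|\ge\Delta$.

If $w_k>0$, every coordinate of $k$ lies in $(-1,\kappa_0/\Delta-1)$. Hence $k\in Q=\{0,\dots,b_0-1\}^D$, where $b_0=\lfloor\kappa_0/\Delta\rfloor$. For all $(c_s)\in\mathbb C^Z$ it follows that
$$\sum_s|c_s|^2=\sum_kw_k\Big|\sum_sc_se_k(s)\Big|^2\le C\Delta^D\sum_{k\in Q}\Big|\sum_sc_se_k(s)\Big|^2 .$$
By duality, the equations $L_s^0(s')=\mathbf 1_{s=s'}$ have a solution with spectrum in $Q$, and the least-norm solution has coefficient $\ell^2$ norm at most $C\Delta^{D/2}$. Cauchy–Schwarz gives $\|L^0_s\|_\infty\le C$.

Now put $n=1+\lfloor(\kappa_1-\kappa_0)/((D+2)\Delta)\rfloor$, so that $n\ge c/\Delta$, and define
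$$L_s(t)=L^0_s(t)\prod_{\alpha=1}^D\Big(\frac1n\sum_{j=0}^{n-1}e^{2\pi ij(t_\alpha-s_\alpha)}\Big)^{D+2}.$$
The product equals 1 at $s$ and has modulus at most $\min\{1,(2n|t-s|)^{-D-2}\}$. Take $b=b_0+(D+2)(n-1)$. The bounds (2) follow from the decay estimate and the separation of $Z$. ∎

The next lemma is a quantitative division with remainder. The remainder costs $r-1$ powers of $\Lambda$, and the quotients cost $r$.

**Lemma 7.** Let $S=S_1\cup\dots\cup S_r$, where each $S_i$ is $\Delta$-separated and $\Delta=\kappa r/m\le1$. There exist

- an integer $\ell$ with $0\le\ell\le h$ and $\ell+1\ge cm$,
- a linear map $I:\mathcal T_{2M}\to\mathcal T_{h-\ell}$, and
- finitely many $q_j\in\mathcal T_{h-\ell}$ vanishing on $S$,

such that every $u\in\mathcal T_{2M}$ can be written as
$$u=Iu+\sum_jq_ju_j,\qquad u_j\in\mathcal T_{2M}, \tag{3}$$
with
$$\|Iu\|_\infty\le B\|u\|_\infty,\qquad\sum_j|q_j(t)|\,\|u_j\|_\infty\le A\|u\|_\infty\quad(t\in\mathbb T^D). \tag{4}$$
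Here $B=C^r\Lambda^{r-1}$ and $A=C^r\Lambda^r$, with $C\ge1$.

*Proof.* **Step 1: extension to the polydisc.** Put $n=2M$, so that $n\ge m\ge r$. Identify $t$ with $\zeta=(e^{2\pi it_\alpha})_{\alpha}$, and likewise $s$ with $\sigma$.

Let $\mathcal P$ be the space of polynomials in $\zeta_1,\dots,\zeta_D,\bar\zeta_1,\dots,\bar\zeta_D$ of degree at most $n$ in each of these $2D$ variables. Their restrictions to the torus lie in $\mathcal T_n$.

Write $\partial_\alpha,\bar\partial_\alpha$ for the Wirtinger derivatives. Let $\|\nabla^lP\|$ be the largest modulus of any such derivative of $P$ of order $l$ on the closed unit polydisc. For $0\le i\le r$ define
$$[P]_i=\max_{0\le l\le r-i}\ \frac{(i+l)!}{l!\,n^{i+l}}\,\|\nabla^lP\|.$$
Directly from the definition,
$$\|P\|_\infty\le\frac{n^i}{i!}[P]_i,\qquad\text{and for }i<r,\quad[P]_{i+1}\le\frac rn[P]_i\le\Delta[P]_i. \tag{5}$$

Extend $u\in\mathcal T_n$ to $U\in\mathcal P$ by replacing $e^{2\pi ikt_\alpha}$ with $\zeta_\alpha^k$ for $k\ge0$, and with $\bar\zeta_\alpha^{|k|}$ for $k<0$. These extensions are harmonic in each variable, so they attain their maximum modulus on the torus. They also form a space closed under all $\partial_\alpha$ and $\bar\partial_\alpha$.

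On the torus, $\zeta_\alpha\partial_\alpha U$ is obtained from $u$ by the Fourier multiplier $\max(k_\alpha,0)$. For $|k_\alpha|\le n$ this multiplier equals $n(1-|k_\alpha-n|/n)_+$, which is the transform of $n$ times a modulated Fejér kernel. Thus $\|\partial_\alpha U\|_\infty\le n\|u\|_\infty$. The same holds for $\bar\partial_\alpha$. Iterating gives
$$[U]_0\le\|u\|_\infty. \tag{6}$$

**Step 2: division at one point.** For $\sigma$ on the torus, define
$$E_sP(\zeta)=\int_0^1P(\sigma+\theta(\zeta-\sigma))\,d\theta,\qquad\Gamma_{s,\alpha}P=E_s\partial_\alpha P-\bar\sigma_\alpha\bar\zeta_\alpha\,E_s\bar\partial_\alpha P .$$
The operator $\Gamma_{s,\alpha}$ maps $\mathcal P$ into itself. On the torus we have $\bar\zeta_\alpha-\bar\sigma_\alpha=-\bar\sigma_\alpha\bar\zeta_\alpha(\zeta_\alpha-\sigma_\alpha)$. The fundamental theorem of calculus therefore gives
$$P(\zeta)=P(\sigma)+\sum_\alpha(\zeta_\alpha-\sigma_\alpha)\,\Gamma_{s,\alpha}P(\zeta)\quad\text{on the torus}. \tag{7}$$

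Let $\partial$ be any first-order Wirtinger derivative, and let $i<r$. Since the polydisc is convex, differentiation under the integral gives
$$\|\nabla^lE_s\partial P\|\le\frac{\|\nabla^{l+1}P\|}{l+1}.$$
Hence $[E_s\partial P]_{i+1}\le[P]_i$.

By the Leibniz rule, $\|\nabla^l(\bar\zeta_\alpha P)\|\le\|\nabla^lP\|+l\|\nabla^{l-1}P\|$. So multiplication by $\bar\zeta_\alpha$ increases each of our norms by a factor of at most $1+r/n\le2$. Therefore
$$[\Gamma_{s,\alpha}P]_{i+1}\le3[P]_i. \tag{8}$$

**Step 3: division on one separated set.** Take $b$ from Lemma 6, so that $rb\le(\kappa_1/\kappa)m$. Put $h'=\lceil rb/2\rceil$ and $\ell=h-h'$. Then
$$\ell+1\ge(m-rb)/2\ge cm>0,$$
and in particular $\ell\ge0$.

Choose integers $c_i\in[0,b]$ with $\sum_{i=1}^rc_i=h'$, and put $J_i=[-c_i,b-c_i]$. Every $J_i$ contains 0, and $J_1+\dots+J_r\subset[-h',h']$.

Take the polynomials of Lemma 6 for $S_i$, and multiply $L_s(t)$ by $e_{-(c_i,\dots,c_i)}(t-s)$. Call the result $L_{i,s}$. By (7), on the torus,
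$$P=\sum_{s\in S_i}P(\sigma)L_{i,s}+\sum_{s\in S_i}\sum_\alpha L_{i,s}\,(\zeta_\alpha-\sigma_\alpha)\,\Gamma_{s,\alpha}P+\Big(1-\sum_{s\in S_i}L_{i,s}\Big)P. \tag{9}$$
The factors $L_{i,s}\cdot(\zeta_\alpha-\sigma_\alpha)$ and $1-\sum_sL_{i,s}$ vanish on $S_i$. These factors, and $L_{i,s}$ itself, have spectrum in $J_i^D$.

By (2), (5) and (8), there is $C_1=C_1(D,\kappa)\ge1$ such that, at every point of the torus,
$$\sum_{s,\alpha}|L_{i,s}|\,|\zeta_\alpha-\sigma_\alpha|\,[\Gamma_{s,\alpha}P]_i+\Big|1-\sum_sL_{i,s}\Big|\,[P]_i\le C_1\Delta\,[P]_{i-1}. \tag{10}$$

**Step 4: iteration.** For $i=0,\dots,r$ we construct an identity
$$u=f_i+\sum_jq_{i,j}P_{i,j}\quad\text{on the torus}$$
with the following properties.

- The polynomials $f_i$ and $P_{i,j}\in\mathcal P$ depend linearly on $u$.
- The $q_{i,j}$ do not depend on $u$, and vanish on $S_1\cup\dots\cup S_i$.
- Both $f_i$ and $q_{i,j}$ have spectrum in $(J_1+\dots+J_i)^D$.
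- For every $t$, we have $\sum_j|q_{i,j}(t)|\,[P_{i,j}]_i\le(C_1\Delta)^i\|u\|_\infty$.

For $i=0$, use $u=0+1\cdot U$ and (6). To pass from $i$ to $i+1$, apply (9) for $S_{i+1}$ to every $P_{i,j}$. Add the terms coming from the first sum in (9) to $f_i$, and keep the other terms as the new products. Inequality (10) gives the last property.

By (2) and (5),
$$\|f_{i+1}-f_i\|_\infty\le C\,\frac{(C_1\Delta n)^i}{i!}\,\|u\|_\infty .$$

Set $Iu=f_r$ and $q_j=q_{r,j}$, and let $u_j$ be the restriction of $P_{r,j}$ to the torus. We have $C_1\Delta n=\gamma r$, where $\gamma=2C_1\kappa\Lambda\ge1$. So (4) holds with the respective constants
$$C\sum_{i<r}\frac{(\gamma r)^i}{i!}\le Ce^r\gamma^{r-1}\qquad\text{and}\qquad\frac{(\gamma r)^r}{r!}\le e^r\gamma^r .$$
These are at most $C^r\Lambda^{r-1}$ and $C^r\Lambda^r$ after enlarging $C$. ∎

The number of terms in (3) may be exponential in $r$. This does not affect the algorithm, because the decomposition is used only in the analysis.

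## 4. Proof of Theorem 1

We use the Bernstein and Nikolskii inequalities. For $g\in\mathcal T_n$, $n\ge1$ and $1\le\varrho\le\infty$, they state that
$$\|\partial g/\partial t_\alpha\|_\varrho\le2\pi n\|g\|_\varrho,\qquad\|g\|_\infty\le Cn^{D/\varrho}\|g\|_\varrho .$$

Let $K_n\ge0$ be the one-dimensional Fejér kernel, with coefficients $(1-|k|/n)_+$. Put $V_n=(2K_{2n}-K_n)^{\otimes D}$. Then $V_n\in\mathcal T_{2n-1}$, $\|V_n\|_1\le3^D$, and $V_n*g=g$ for $g\in\mathcal T_n$.

For $v\in\mathbb C^X$, define $Wv(t)=\langle V_{2M}(t-\cdot)\,v\rangle$. Then
$$Wu=u\quad(u\in\mathcal T_{2M}),\qquad\|Wv\|_\varrho\le3^D\|v\|_{X,\varrho}. \tag{11}$$
The identity holds because the grid average is exact on $\mathcal T_{6M-1}$. For the inequality, note that $|V_{2M}|\le(2K_{4M}+K_{2M})^{\otimes D}$. The integral and every shifted grid average of this majorant equal $3^D$, so Jensen's inequality applies.

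By (1) and (11), $|(y-\mu)(f)|\le3^D\delta\|f\|_{X,p'}$ for $f\in\mathcal T_m$. The Hahn–Banach theorem gives $z\in\mathbb C^X$ such that
$$y(f)=\langle yf\rangle=\mu(f)+\langle zf\rangle\quad(f\in\mathcal T_m),\qquad\|z\|_{X,p}\le3^D\delta. \tag{12}$$
Apply Lemma 7 to the support $S$ of $\mu$.

**Step 1: the minimum is at most $CB$.** Let $G_0$ be the matrix of the map $v\mapsto(IWv)|_X$. It satisfies (b). Its largest absolute row sum is its norm on $\ell^\infty(X)$, which is at most $3^DB$. Define $R_0$ and $\nu_0\in\mathcal T_{2M+h}$ by
$$R_0=\operatorname{diag}(z)(\mathrm{Id}-G_0),\qquad\nu_0(f)=\mu(f)+\langle zf\rangle\quad(f\in\mathcal T_{2M+h}).$$
Then (a) holds by (12).

Let $u\in\mathcal T_{2M}$ and $q\in\mathcal T_h$. The polynomial $G_0u=Iu$ agrees with $u$ on $S$, and $q\,G_0u\in\mathcal T_m$. Hence
$$\nu_0(uq)=\mu(q\,G_0u)+\langle zuq\rangle=\langle qy\,G_0u\rangle+\langle qz\,(u-G_0u)\rangle .$$
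This is (c). Finally, $|R_0|\le(1+3^DB)|z|$. So the point $(\nu,G,R)$ returned by the program has value
$$\beta\le CB. \tag{13}$$

**Step 2: the error is small on multiples of polynomials vanishing on $S$.** Let $q\in\mathcal T_h$ vanish on $S$, and let $u\in\mathcal T_{2M}$. Then $\mu(uq)=0$ and $\mu(q\,Gu)=0$. By (b), $q\,Gu\in\mathcal T_m$. So (c) and (12) give
$$(\nu-\mu)(uq)=\langle\, q\,(z\cdot Gu+Ru)\,\rangle .$$
Consequently,
$$|(\nu-\mu)(uq)|\le\|u\|_\infty\,\big\langle\,|q|\,(\beta|z|+|R|)\,\big\rangle. \tag{14}$$

**Step 3: general test functions.** Let $\psi\in\mathcal T_\ell$ and $u\in\mathcal T_{2M}$, and multiply (3) by $\psi$. By (a) and (12),
$$(\nu-\mu)(\psi\,Iu)=\langle z\psi\,Iu\rangle .$$
Each $\psi q_j$ lies in $\mathcal T_h$ and vanishes on $S$, so (14) applies to the remaining terms. Summing and using (4), we obtain
$$|(\nu-\mu)(\psi u)|\le\|u\|_\infty\,\langle|\psi|\,\mathcal E\rangle,\qquad\mathcal E=B|z|+A(\beta|z|+|R|). \tag{15}$$
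By (12), (13) and the definition of $\beta$,
$$\|\mathcal E\|_{X,p}\le CAB\,\delta .$$
For $p=1$, taking $\psi=1$ already gives $\|\nu-\mu\|_{M,1}\le CAB\varepsilon$.

**Step 4: all $p$.** Let $F=K_{\ell+1}^{\otimes D}\in\mathcal T_\ell$, and put $F_x=F(\cdot-x)$ for $x\in\mathbb T^D$. Then $F\ge0$, $\int F=\langle F_x\rangle=1$, and
$$\|F\|_{p'}\le(\ell+1)^{D/p},\qquad\|F\|_2^2\ge c(\ell+1)^D .$$
For $g\in\mathcal T_M$ we have $F_xg\in\mathcal T_{2M}$ and
$$g=\|F\|_2^{-2}\int F_x\cdot(F_xg)\,dx .$$
Apply (15) with $\psi=F_x$ and $u=F_xg$, and then Nikolskii's inequality. This gives
$$|(\nu-\mu)(g)|\le CM^{D/p'}\|F\|_2^{-2}\int\|F_xg\|_{p'}\,\langle F_x\mathcal E\rangle\,dx .$$

By Fubini's theorem, the $L^{p'}(dx)$ norm of the first factor in the integral is at most $\|F\|_{p'}\|g\|_{p'}$. By Jensen's inequality, the $L^p(dx)$ norm of the second is at most $\|\mathcal E\|_{X,p}$. Hölder's inequality gives
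$$|(\nu-\mu)(g)|\le C\Big(\frac M{\ell+1}\Big)^{D/p'}AB\,\delta\,\|g\|_{p'} .$$
Since $\ell+1\ge cm$ and $\delta=m^{D/p'}\varepsilon$, we conclude that
$$\|\nu-\mu\|_{M,p}\le CAB\,\varepsilon\le C^{2r+1}\Lambda^{2r-1}\varepsilon\le(C^3\Lambda)^{2r-1}\varepsilon .\qquad∎$$

## 5. Grids, the line, and optimality

**Proof of Corollary 2.** For each grid point $s$, put $g_s=N^{-D}K_N^{\otimes D}(\cdot-s)\in\mathcal T_N$. These functions are nonnegative, sum to 1, and each has integral $N^{-D}$. On the grid, $g_s(s')=\mathbf 1_{s=s'}$. Jensen's inequality gives
$$\Big\|\sum_sv_sg_s\Big\|_{p'}\le N^{-D/p'}\|v\|_{\ell^{p'}}.$$
By duality, every measure $\lambda$ satisfies
$$\|(\lambda(g_s))_s\|_{\ell^p}\le\|\lambda\|_{N,p}. \tag{16}$$
Set $\hat x_s=\nu(g_s)$. Since $x_s=\mu(g_s)$, the claim follows from (16) and Theorem 1. ∎

**Proof of Corollary 3.** Truncation preserves the hypothesis, and both sides of the inequality converge under truncation. So we may assume the supports are finite. Taking every $r$-th atom splits each support into $r$ sets that are $(2\pi\kappa r/\Omega)$-separated.

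For large $N$, map $t$ to $t/(N\theta)\in\mathbb T$, and put $m=\lceil N\Omega\theta/(2\pi)\rceil$. Both image measures lie in $\mathcal R(r)$ and on the grid of spacing $1/N$. Apply Corollary 2 to the exact data of $\mu$, with any $\varepsilon>\|\mu-\mu'\|_{m,2}$. Both measures satisfy (1), so the triangle inequality gives
$$\|x-x'\|_{\ell^2}\le2(CN/m)^{2r-1}\|\mu-\mu'\|_{m,2}.$$
As $N\to\infty$, we have $N/m\to2\pi/(\Omega\theta)$. The Riemann sum $\|\mu-\mu'\|_{m,2}^2$ converges to $\Omega^{-1}\int_{-\Omega}^\Omega|\hat\mu-\hat\mu'|^2$. ∎

**Proof of Proposition 5.** For part 1, let
$$\lambda=\sum_{j=0}^{2r-1}(-1)^j\binom{2r-1}j\,\delta_{(j/M,0,\dots,0)}.$$
Its positive and negative parts each have $r$ atoms, so both belong to $\mathcal R(r)$. Its coefficient vector has $\ell^p$ norm at least 1, so $\|\lambda\|_{M,p}\ge1$ by (16).

For $g\in\mathcal T_m$, the number $\lambda(g)$ is a finite difference of order $2r-1$. The Bernstein and Nikolskii inequalities give
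$$|\lambda(g)|\le(2\pi m/M)^{2r-1}\|g\|_\infty\le C(2\pi m/M)^{2r-1}m^{D/p'}\|g\|_{p'}.$$
Rescale $\lambda$ by the factor $C^{-1}(M/(2\pi m))^{2r-1}\varepsilon$. The exact data of its positive part then satisfy (1) for both parts. On one of the two, any estimator errs by at least half their distance.

For part 2, put $\Delta=\kappa r/m$ and $k=r\lfloor1/\Delta\rfloor$. Then $k>m(1-\Delta)/\kappa\ge m$. Every coset of $k^{-1}\mathbb Z/\mathbb Z$ is a union of $r$ sets that are $\Delta$-separated. The uniform probability measures on these cosets all have the same Fourier coefficients up to frequency $m$. ∎

## 6. Proof of Theorem 4

We first extrapolate to a bandwidth at which the atoms are well separated. We then locate them with a convex variant of the MUSIC function [18].

Put $n=\lceil\kappa/\tau\rceil$ and $M=3n$, so that $M\ge m$ and $3\le M\tau\le6\kappa$. Theorem 1 with $p=\infty$ gives $\nu$ such that
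$$|(\nu-\mu)(g)|\le\eta M^D\|g\|_1\quad(g\in\mathcal T_M),\qquad\eta=(CM/m)^{2r-1}\varepsilon. \tag{17}$$
By choosing the constant in $\eta_*$, we can make $\eta_*/\eta$ exceed any given constant. It therefore suffices to prove the error bounds with $C\eta$ in place of $\eta_*$, assuming that $\min|a_s|/\eta$ exceeds a sufficiently large constant.

**A function that measures distance to $S$.** Define
$$\mathcal K=\{q\in\mathcal T_n:\ |q|\le1\ \text{and}\ |V_n*(q\nu)|\le3^D\eta M^D\ \text{on }X\},\qquad\varphi(t)=\max_{q\in\mathcal K}\operatorname{Re}q(t).$$
We claim that for some $C_2\ge1$, all $t\in\mathbb T^D$ and all $s\in S$,
$$C_2^{-1}\min\Big\{1,\frac{\operatorname{dist}(t,S)}\tau\Big\}\le\varphi(t)\le C_2\Big(\frac\eta{|a_s|}+\frac{|t-s|}\tau\Big). \tag{18}$$
Take the polynomials $L_s$ of Lemma 6 for $Z=S$ and $\Delta=\tau$.

For the upper bound, let $q\in\mathcal K$. By (11), the two bounds defining $\mathcal K$ hold on the whole torus, up to a factor $3^D$. Since $\|L_s\|_1\le CM^{-D}$,
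$$|\nu(L_sq)|=\Big|\int L_s\cdot V_n*(q\nu)\Big|\le C\eta .$$
By (17), $|a_sq(s)|=|\mu(L_sq)|\le C\eta$. Bernstein's inequality gives $|q(t)-q(s)|\le C|t-s|/\tau$, which proves the upper bound.

For the lower bound, note that (17) places in $\mathcal K$ every $q\in\mathcal T_n$ that vanishes on $S$ and has $\|q\|_\infty\le1$. Fix $t$, and let $\alpha(s)$ be a coordinate in which the distance $|t-s|$ is attained. Consider
$$q=\omega_0\Big(1-\sum_sL_s\Big)+\tau^{-1}\sum_s\omega_sL_s\cdot(\zeta_{\alpha(s)}-\sigma_{\alpha(s)}),$$
where the unimodular constants $\omega_0,\omega_s$ make every term nonnegative at $t$. This polynomial lies in $\mathcal T_n$ and vanishes on $S$. By (2), $\|q\|_\infty\le C$. Moreover,
$$q(t)\ge\Big|1-\sum_sL_s(t)\Big|+\frac{\operatorname{dist}(t,S)}\tau\sum_s|L_s(t)|\ge\min\Big\{1,\frac{\operatorname{dist}(t,S)}\tau\Big\}.$$
This proves (18).

**Locations.** Let $X_j$ be the uniform grid of spacing $2^{-j}/M$. For $t\in X_j$, compute $\varphi(t)$ to accuracy $2^{-j}$. Call $t$ *good* if the computed value is at most $3C_22^{-j}$.

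Put $\rho_j=4C_2^22^{-j}\tau$, and let $j_0$ be the least $j$ with $\rho_j\le\tau/8$. For $j\ge j_0$, inequality (18) has two consequences.

- Every good point of $X_j$ is within $\rho_j$ of $S$.
- If $2^{-j}\ge\eta/|a_s|$, then a point of $X_j$ nearest to $s$ is good.

We may assume $\min|a_s|\ge2^{j_0}\eta$. The good points of $X_{j_0}$ then form exactly $|S|$ groups. Each group has diameter at most $\tau/4$, and different groups are at least $3\tau/4$ apart. This determines $|S|$. Choose one point from each group.

Suppose we have a good point $t_j\in X_j$ within $\rho_j$ of $s$. Test the at most $C$ points of $X_{j+1}$ within $2\rho_j$ of $t_j$. They include a point nearest to $s$, and all of them are at least $5\tau/8$ from the other atoms. So any good point among them is within $\rho_{j+1}$ of $s$, and we take it as $t_{j+1}$.

Stop when no tested point is good, or when $2^{-j}\le\eta/a_{\max}$. In either case $2^{-j}\le2\eta/|a_s|$. The estimate $\hat s=t_j$ therefore satisfies
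$$|\hat s-s|\le\min\{\tau/8,\ C\tau\eta/|a_s|\}. \tag{19}$$

**Amplitudes.** The estimated locations are $(\tau/2)$-separated. Fix $s\in S$. The least-norm construction in Lemma 6 computes $g\in\mathcal T_M$ with $g(\hat s')=\mathbf 1_{s=s'}$ for all $s'\in S$ and $\|g\|_1\le C\tau^D$. Put $\hat a_s=\nu(g)$. By (17) and (19),
$$|\hat a_s-a_s|\le C\eta+\sum_{s'}|a_{s'}|\,|g(s')-g(\hat s')|\le C\eta+C\eta\tau\sum_{s'}|\nabla g(\xi_{s'})|.$$
Here $\xi_{s'}$ maximizes $|\nabla g|$ on the segment from $s'$ to $\hat s'$.

The points $\xi_{s'}$ are $(\tau/2)$-separated, and $|V_M(t)|\le CM^D\prod_\alpha(1+M|t_\alpha|)^{-2}$. Hence $\sum_{s'}|V_M(\xi_{s'}-t)|\le CM^D$ for every $t$. Since $\nabla g=V_M*\nabla g$, Bernstein's inequality gives
$$\sum_{s'}|\nabla g(\xi_{s'})|\le CM^D\|\nabla g\|_1\le C/\tau .$$
Thus $|\hat a_s-a_s|\le C\eta$.

**Cost.** We evaluate $\varphi$ at $O(M^D\log(a_{\max}/\eta))$ points. Each evaluation maximizes a linear function over the explicit bounded convex set $\mathcal K$. By (17), this set contains a ball about the origin of radius $\eta/(a_{\max}\operatorname{poly}(M^D))$. The ellipsoid method therefore reaches the required accuracy in $\operatorname{poly}(M^D,\log(a_{\max}/\eta))$ operations. Since $\eta\ge\varepsilon$, this is within the stated bound. ∎

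## 7. Remarks

**Unknown noise level.** If $r$ and $\kappa$ are known, then $\varepsilon$ is not needed. Minimize $\||R|\|_{X,p}$ subject to (a)–(c) and $\||G|\|_{X,\infty}\le3^DB$. The point $(\nu_0,G_0,R_0)$ remains feasible. The proof of Theorem 1 then gives the same bound with $\varepsilon=\|y-\mu\|_{m,p}$.

**The linear program of [2] is not minimax.** Fix $f_c>r$, and take a finite difference of order $2r$ on the grid of spacing $1/N$. Let the true signal be its negative part, which has $r$ atoms. Let the data be the exact data of its positive part, which has $r+1$ atoms. The noise is then $O(N^{-2r})$.

A nonnegative measure with at most $f_c$ atoms is the only nonnegative measure with its data. So the program of [2] returns the positive part, and its error is at least 1. The exponent $2r$ is therefore sharp for that program, whereas Corollary 2 attains $2r-1$.

**What remains open.** The threshold $\kappa>\sqrt D$ is shown to be sharp only for $D=1$. The constant $C$ is not optimized. The program has on the order of $M^{2D}$ variables, and it would be useful to reach the same rate in nearly linear time.
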